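# Non-degenerate minimal submanifolds as singular sets of $p$-harmonic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a non-degenerate, null-homologous minimal submanifold of any codimension $k\ge2$ in a closed manifold. For $p<k$ close to $k$, we construct stationary $p$-harmonic maps to $S^{k-1}$ whose singular set, up to a set of lower dimension, is homeomorphic to $M$ and converges to $M$ as $p\uparrow k$. The starting point is the mountain pass geometry of De Philippis–Pigati, which we use without any gradient flow. The construction also gives Ginzburg–Landau solutions concentrating on $M$, in every codimension $k\geq 2$.

## 1. Introduction

### 1.1. Background and statement of the problem

The map $z/|z|$, from the unit ball of $\mathbb R^k$ to $S^{k-1}$, has finite $p$-energy exactly when $p<k$, and this energy grows like $(k-p)^{-1}$. For $p$ slightly below $k$, a map from an $n$-manifold to $S^{k-1}$ can therefore be singular in codimension $k$. To leading order, the cost is proportional to the $(n-k)$-area of the singularity.

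When $n=k$ the singularities of minimizers are points. They were analyzed by Hardt–Lin [HL2] and Hardt–Lin–Wang [HLW], and Chen–Hardt [CH] took up the problem of prescribing their position. When $n>k$, the rescaled $p$-energy $\Gamma$-converges to the area, and the singularities of minimizers approach area-minimizing cycles [CFP, CLOO]. For $k=2$, Stern [St] proved that singular sets of stationary maps, under the natural energy bound, converge to stationary varifolds. We study the converse problem.

> *Given a minimal submanifold $M$ of codimension $k$, is there a stationary $p$-harmonic map to $S^{k-1}$ whose singular set is a perturbation of $M$?*

If $M$ is a strict local minimizer of the area, the argument of Kohn–Sternberg [KS] gives maps whose energy concentrates on $M$. For unstable $M$ we know of no result, for any $k$.

More is known for phase-field energies. Pacard–Ritoré [PR] realized non-degenerate minimal hypersurfaces as limits of Allen–Cahn solutions. In codimension two, the program of Jerrard–Sternberg [JS] was carried out for geodesics by Colinet–Jerrard–Sternberg [CJS] and in all dimensions by De Philippis–Pigati [DP]; see [BdP] for a gluing construction. Recently Badran [Ba] reached codimension three, with the $SU(2)$-Yang–Mills–Higgs energy. To our knowledge, codimension four and higher has remained open.

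We borrow two ideas from [DP]:

- after a finite-dimensional penalization, $M$ strictly minimizes the mass in a *flat* neighborhood;
- the unstable directions of $M$ can be transferred to maps by diffeomorphisms which are isometric on the normal spaces.

The remainder of their proof needs the convergence of the gradient flows to Brakke flows, with a density lower bound. No such theory is available for the degenerate energies considered here, and we replace it with a direct minimization. Informally, the outcome is the following (see Theorems 2 and 3).

**Theorem.** *Every non-degenerate, null-homologous minimal submanifold of codimension $k\ge2$ is the limit of the top-dimensional singular sets of stationary $p$-harmonic maps to $S^{k-1}$. It is also the concentration set of solutions to the $\mathbb R^k$-valued Ginzburg–Landau system.*

### 1.2. Two energies approximating the area in codimension $k$

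Throughout, $(N^n,g)$ is closed and oriented, $2\le k<n$ and $m:=n-k$. We write $\alpha_m$ for the volume of the unit ball of $\mathbb R^m$, and set $\sigma:=\mathcal H^{k-1}(S^{k-1})$ and $c_k:=(k-1)^{k/2}\sigma$. Let $0<\epsilon\le\frac12$.

The rescaled $p$-energy is
$$E_\epsilon(u):=\frac{\epsilon}{c_k}\int_N|du|^p,\qquad p:=k-\epsilon,\quad u\in W^{1,p}(N,S^{k-1}).\tag{1}$$
A map is *stationary $p$-harmonic* if it is critical for variations of both the target and the domain. Its singular set $\operatorname{Sing}(u)$ is the complement of the largest open set where it is continuous, and hence $C^{1,\alpha}$.

The Ginzburg–Landau energy is
$$E_\epsilon(u):=\frac1{c_k\log(1/\epsilon)}\int_N\Big(|du|^k+\frac{W(u)}{\epsilon^k}\Big),\qquad u\in W^{1,k}(N,\mathbb R^k),\tag{2}$$
and in this case we set $p:=k$. Here $W$ is smooth and radial, equals $(1-|y|^2)^2$ for $|y|\le2$, has positive radial derivative for $|y|>1$, and is a multiple of $|y|^k$ for large $|y|$. Our solutions satisfy $|u|\le1$, so they solve the equation for the usual quartic potential.

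In both cases $\mu(u)$ denotes the energy density, a measure of total mass $E_\epsilon(u)$. The Jacobian is the $m$-current $J(u):=dj(u)$, where
$$j(u):=\frac1\sigma\sum_{i=1}^k(-1)^{i-1}u^i\,du^1\wedge\dots\wedge\widehat{du^i}\wedge\dots\wedge du^k,\qquad\langle J(u),\beta\rangle:=(-1)^k\int_Nj(u)\wedge d\beta .$$
For orientation-preserving diffeomorphisms we have $J(u\circ\Phi^{-1})=\Phi_*J(u)$. Since $p>k-1$, the weak continuity of minors shows that $J$ is sequentially continuous for the weak topology of $W^{1,p}$.

We will use the following half of $\Gamma$-convergence.

**Theorem 1** ([ABO] for (2), [CFP] for (1)). *Let $h_j\to h$ be locally uniformly converging smooth metrics on an oriented $n$-manifold. Let $\epsilon_j\to0$, and let $u_j$ have locally bounded energy $E_{\epsilon_j}$ with respect to $h_j$. Along a subsequence,*
$$J(u_j)\rightharpoonup S,\qquad\mu(u_j)\rightharpoonup\mu,\qquad|S|\le\mu,$$
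*where $S$ is a locally integral $m$-cycle and $|S|$ is its weight with respect to $h$.*

The cited works deal with Euclidean domains. Section 7 deduces both cases of the statement from [ABO].

Let $M^m\subset N$ be closed, smooth, embedded and oriented. We call a family $(u_\epsilon)$, or a sequence, *optimal* for $M$ if
$$J(u_\epsilon)\rightharpoonup[\![M]\!],\qquad E_\epsilon(u_\epsilon)\to\mathcal H^m(M).$$
By Theorem 1 and equality of the total masses, optimal families satisfy $\mu(u_\epsilon)\rightharpoonup\mathcal H^m\llcorner M$.

### 1.3. Main theorem, strategy and auxiliary results

We say that a minimal submanifold is *non-degenerate modulo isometries* if each of its Jacobi fields is the normal part of a Killing field of $N$. For a generic metric there are no nontrivial Jacobi fields at all [W1]. The weaker condition, used for hypersurfaces in [CG], also allows symmetric ambient spaces.

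**Theorem 2.** *Let $M^m\subset N^n$ be a closed, embedded, oriented minimal submanifold of codimension $k\ge2$. Assume that $M$ is non-degenerate modulo isometries and that $[\![M]\!]=0$ in $H_m(N;\mathbb Z)$. For every $p<k$ close enough to $k$ there is a stationary $p$-harmonic map $u_p:N\to S^{k-1}$ such that, setting $Z_p:=\operatorname{spt}J(u_p)\subseteq\operatorname{Sing}(u_p)$:*

1. *$\frac{k-p}{c_k}|du_p|^p\,\mathcal H^n\rightharpoonup\mathcal H^m\llcorner M$ and $J(u_p)\rightharpoonup[\![M]\!]$ as $p\uparrow k$;*
2. *$Z_p$ is homeomorphic to $M$ and converges to $M$ in the Hausdorff distance;*
3. *$\operatorname{Sing}(u_p)\setminus Z_p$ has Hausdorff dimension at most $m-1$, and is empty if $k=2$.*

A homological assumption is unavoidable, since $J(u)$ is exact. The normal bundle need not be trivial. For $k\ge3$ we have $\pi_k(S^{k-1})\ne0$, so singularities of lower dimension are to be expected. We do not claim that $Z_p$ is smooth.

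Theorem 2 is the combination of the next two results.

**Theorem 3.** *Let $M$ be as in Theorem 2. For $\epsilon$ small there are*

- *stationary $p$-harmonic maps $v_\epsilon$, in the case of (1),*
- *critical points $v_\epsilon$ with $|v_\epsilon|\le1$, in the case of (2),*

*which form an optimal family for $M$.*

For (2) with $k=2$ and no Jacobi fields, this is a new proof of a result of [DP].

**Theorem 4.** *Let $M^m\subset N$ be any closed, embedded, oriented submanifold. If $(u_p)$ is an optimal family for $M$ consisting of stationary $p$-harmonic maps, then conclusions 2 and 3 of Theorem 2 hold for $p$ close to $k$.*

To prove Theorem 3 we take diffeomorphisms $\Phi_w$ pushing $M$ in its unstable directions, and a map $P$ recording the displacement of a cycle. Among maps whose Jacobian is close to $M$, we minimize
$$u\mapsto\max_wE_\epsilon(u\circ\Phi_w^{-1})+\lambda|P(J(u))|^2.$$
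The order of the two operations matters. Minimizing first in $u$ would leave a function of $w$ which need not be differentiable. In contrast, $w\mapsto E_\epsilon(u\circ\Phi_w^{-1})$ is strictly concave along every optimal family, so its maximum is differentiable in $u$. Varying along the $\Phi_w$ then shows that the penalization vanishes at a minimizer. This is in the spirit of Nehari's method [SW], and concavity along families of diffeomorphisms was used for varifolds by Marques–Neves [MN].

For Theorem 4 we show that the energy density ratios are at most $1+o(1)$ at all small scales. A blow-up which carries a nontrivial cycle must then be a plane, and this leads to Reifenberg flatness. Related arguments appear in [HL1] for minimizers from $B^4$ to $S^2$, and in [PS] for Ginzburg–Landau vortices.

## 2. Definition of the family $(\Phi_w)$ and of the min-max functional

Let $M$ be as in Theorem 2. We denote by $d_M$ the distance from $M$, by $\pi$ the nearest point projection, and by $L$ the Jacobi operator. Choose $L^2$-orthonormal eigensections such that $\varphi_1,\dots,\varphi_\ell$ span the negative eigenspaces of $L$ and $\varphi_{\ell+1},\dots,\varphi_q$ span its kernel. For $\ell<i\le q$, let $K_i$ be a Killing field with normal part $\varphi_i$.

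The next result builds on White's minimax theorem [W2]. It is proved in arbitrary dimension and codimension in [DP, Theorem 8 and Section 2] (arXiv numbering).

**Theorem 5** ([DP]). *Suppose that $\ker L=0$. There are smooth $m$-forms $\omega_1,\dots,\omega_\ell$ on $N$ and constants $\lambda,\delta_1>0$ such that, with $P(S):=(\langle S,\omega_i\rangle)_i$,*
$$\mathbb M(S)+\lambda|P(S)|^2>\mathcal H^m(M)$$
*for every integral cycle $S\ne[\![M]\!]$ such that $S-[\![M]\!]$ bounds a current of mass less than $\delta_1$.*

Near $M$ the forms are $\omega_i=\langle\operatorname{grad}\frac12d_M^2,\varphi_i\rangle\,\pi^*\mathrm{vol}_M$, with $\varphi_i$ extended by parallel transport. Hence
$$P([\![M]\!])=0,\qquad\int_M\mathcal L_X\omega_i=\int_M\langle X,\varphi_i\rangle\quad\text{for every vector field }X.\tag{3}$$

Fix a sequence $(\beta_i)$ of smooth $m$-forms which is dense in the $C^0$-norm, and let
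$$D(S):=\sum_i2^{-i}\min\{1,|\langle S-[\![M]\!],\beta_i\rangle|\}.$$
This function is sequentially continuous for the weak convergence of currents.

**Lemma 6.** *Without assuming $\ker L=0$, there are forms $\omega_1,\dots,\omega_q$ satisfying (3) and constants $\lambda,\delta_0>0$ with the following property. The only integral cycle with*
$$D(S)\le\delta_0,\qquad\mathbb M(S)+\lambda|P(S)|^2\le\mathcal H^m(M)$$
*is $S=[\![M]\!]$.*

*Proof.* Let $g':=e^{-\tau\psi}g$, where $\psi\ge0$ is smooth and equals $d_M^2$ near $M$. Then $g'=g$ along $M$, and $M$ is minimal for $g'$, with Jacobi operator $L-m\tau$. For $\tau>0$ small this operator is invertible, and its negative eigenspaces are spanned by $\varphi_1,\dots,\varphi_q$. We apply Theorem 5 to $g'$. Since $g'\le g$, its conclusion holds for the $g$-mass as well.

If no $\delta_0$ worked, we would have counterexamples $S_j$ with bounded mass and $D(S_j)\to0$, so that $S_j\rightharpoonup[\![M]\!]$. By the Federer–Fleming compactness theorem and the isoperimetric inequality, $S_j-[\![M]\!]$ would eventually bound a current of arbitrarily small mass. This is a contradiction. ∎

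For $w\in\mathbb R^\ell$ small and $x\in M$, let
$$x_w:=\exp_x\Big(\sum_{i\le\ell}w_i\varphi_i(x)\Big),\qquad M_w:=\{x_w:x\in M\}.$$
Parallel transport, followed by orthogonal projection and polar decomposition, gives isometries $R_w(x):T_x^\perp M\to T^\perp_{x_w}M_w$. They are smooth in $(x,w)$, with $R_0=\mathrm{id}$. Near $M$ we set
$$\Phi_w(\exp_xz):=\exp_{x_w}(R_w(x)z),\qquad z\in T_x^\perp M.$$
Interpolating with the identity away from $M$, we obtain a smooth family of diffeomorphisms of $N$ with $\Phi_0=\mathrm{id}$. These are the deformations used in [DP, Proposition 15].

The function $A(w):=\mathcal H^m(M_w)$ has $\nabla A(0)=0$ and $\nabla^2A(0)<0$. We fix a small closed ball $\mathbb B\subset\mathbb R^\ell$, centered at $0$, on which $\nabla^2A<0$ (if $\ell=0$, then $\mathbb B=\{0\}$). Finally, we define
$$F_\epsilon(u,w):=E_\epsilon(u\circ\Phi_w^{-1}),\qquad G_\epsilon(u):=\max_{w\in\mathbb B}F_\epsilon(u,w)+\lambda|P(J(u))|^2.$$
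Note that $F_\epsilon(u,w)$ is the energy of $u$ in the metric $g_w:=\Phi_w^*g$. In particular, it is smooth in $w$ for every $u$.

The following two facts are proved in Sections 4 and 5.

**Proposition 7.** *If $(u_j)$ is an optimal sequence for $M$, then $F_{\epsilon_j}(u_j,\cdot)\to A$ in $C^2(\mathbb B)$.*

**Proposition 8.** *If $[\![M]\!]=0$ in $H_m(N;\mathbb Z)$, then both energies admit an optimal family for $M$.*

## 3. Proof of Theorem 3 assuming Propositions 7 and 8

**Step 1 (minimization).** Let $\mathcal U_\epsilon$ be the set of maps in the domain of $E_\epsilon$ with $D(J(u))\le\delta_0$. The family given by Proposition 8 eventually belongs to $\mathcal U_\epsilon$. By Proposition 7 and (3), along this family $G_\epsilon$ converges to $\max_{\mathbb B}A=\mathcal H^m(M)$.

Each $F_\epsilon(\cdot,w)$ is weakly lower semicontinuous, and therefore so is the maximum over $w$. The functions $P\circ J$ and $D\circ J$ are weakly sequentially continuous. Since $G_\epsilon\ge E_\epsilon$, minimizing sequences are bounded in $W^{1,p}$. Hence $G_\epsilon$ has a minimizer $u_\epsilon$ in $\mathcal U_\epsilon$, and
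$$\limsup_{\epsilon\to0}\big[E_\epsilon(u_\epsilon)+\lambda|P(J(u_\epsilon))|^2\big]\le\limsup_{\epsilon\to0}G_\epsilon(u_\epsilon)\le\mathcal H^m(M).\tag{4}$$

**Step 2 (the minimizers are optimal).** By Theorem 1 and (4), any sequence $\epsilon_j\to0$ has a subsequence along which $J(u_{\epsilon_j})$ converges to an integral cycle $S$ with
$$D(S)\le\delta_0,\qquad\mathbb M(S)+\lambda|P(S)|^2\le\mathcal H^m(M).$$
Lemma 6 gives $S=[\![M]\!]$. Using Theorem 1 and (4) once more, we see that $(u_\epsilon)$ is optimal.

It follows that $D(J(u_\epsilon))<\delta_0$ for $\epsilon$ small. Moreover, by Proposition 7, $F_\epsilon(u_\epsilon,\cdot)$ is strictly concave on $\mathbb B$. Its unique maximum point $w_\epsilon$ is interior and tends to $0$. Therefore
$$v_\epsilon:=u_\epsilon\circ\Phi_{w_\epsilon}^{-1}$$
is an optimal family too. We now fix $\epsilon$ small and show that $v_\epsilon$ is critical.

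**Step 3 (the first variation).** Let $v^t$ be one of the following variations of $v_\epsilon$:

- $v_\epsilon\circ\Psi_t^{-1}$, for a smooth path of diffeomorphisms with $\Psi_0=\mathrm{id}$;
- $(v_\epsilon+t\psi)/|v_\epsilon+t\psi|$ with $\psi$ smooth, in the case of (1);
- $v_\epsilon+t\psi$ with $\psi\in W^{1,k}$, in the case of (2).

Set $u^t:=v^t\circ\Phi_{w_\epsilon}$, which belongs to $\mathcal U_\epsilon$ for $t$ small. The function $f(t,w):=F_\epsilon(u^t,w)$ and its derivative $\partial_tf$ are jointly continuous, and $P(J(u^t))$ is differentiable in $t$. For the first kind of variation, this is seen by moving the diffeomorphisms onto the metric and onto the forms $\omega_i$.

If $w^t$ maximizes $f(t,\cdot)$, then $w^t\to w_\epsilon$ as $t\to0$, by uniqueness of $w_\epsilon$. Also,
$$f(t,w_\epsilon)-f(0,w_\epsilon)\le\max_wf(t,w)-\max_wf(0,w)\le f(t,w^t)-f(0,w^t).$$
Hence $\max_wf(t,w)$ is differentiable at $t=0$, with derivative $\partial_tf(0,w_\epsilon)$. Since $f(t,w_\epsilon)=E_\epsilon(v^t)$, the minimality of $u_\epsilon$ gives
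$$\frac d{dt}\Big|_{t=0}E_\epsilon(v^t)+2\lambda\,P(J(u_\epsilon))\cdot\frac d{dt}\Big|_{t=0}P(J(u^t))=0.\tag{5}$$

**Step 4 (the multiplier vanishes).** We apply (5) to $q$ paths of diffeomorphisms. For $i\le\ell$ we take $\Psi^i_t:=\Phi_{w_\epsilon+te_i}\circ\Phi_{w_\epsilon}^{-1}$, and for $i>\ell$ we take the flow of $K_i$. The first term in (5) vanishes in both cases. For $i\le\ell$ this holds because $E_\epsilon(v^t)=F_\epsilon(u_\epsilon,w_\epsilon+te_i)$. For $i>\ell$ it holds because the energy is invariant under isometries.

Let $X_i^\epsilon$ be the velocity at $t=0$ of $\Phi_{w_\epsilon}^{-1}\circ\Psi_t^i\circ\Phi_{w_\epsilon}$. The current $J(u^t)$ is the image of $J(u_\epsilon)$ under this diffeomorphism, so (5) becomes
$$\sum_{h=1}^qP_h(J(u_\epsilon))\,\langle J(u_\epsilon),\mathcal L_{X_i^\epsilon}\omega_h\rangle=0,\qquad i=1,\dots,q.$$
As $\epsilon\to0$, the fields $X_i^\epsilon$ converge smoothly to fields whose normal parts along $M$ are the $\varphi_i$. By the Banach–Steinhaus theorem and (3),
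$$\langle J(u_\epsilon),\mathcal L_{X_i^\epsilon}\omega_h\rangle\to\int_M\langle\varphi_i,\varphi_h\rangle=\delta_{ih}.$$
Thus $P(J(u_\epsilon))=0$ for $\epsilon$ small, and (5) says that $v_\epsilon$ is critical for all the variations listed above.

In the case of (2), we finally test the equation with $\psi:=(1-|v_\epsilon|^{-1})_+v_\epsilon$. We have $\langle dv_\epsilon,d\psi\rangle\ge0$, while $\nabla W(v_\epsilon)\cdot\psi>0$ wherever $|v_\epsilon|>1$. Hence $|v_\epsilon|\le1$. ∎

**Remark 9.** The function $w\mapsto E_\epsilon(u_\epsilon\circ\Phi_w^{-1})$ has a non-degenerate maximum at $w_\epsilon$. The solutions therefore inherit the $\ell$ unstable directions of $M$, as deformations of the domain.

## 4. Proof of Proposition 7: concavity along optimal sequences

Let $\mu_j:=\mu(u_j)$, and let $\nu_j\le\mu_j$ be the part of $\mu_j$ coming from $|du_j|^p$. On a tubular neighborhood $U$ of $M$, choose a smooth field $\Pi$ of orthogonal projections of rank $m$ which projects onto $T_xM$ at each $x\in M$. Set
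$$t_j:=|du_j\circ\Pi|^2/|du_j|^2\in[0,1],$$
with $t_j:=0$ where $du_j=0$. We first claim that
$$\int_Ut_j\,d\nu_j\to0.\tag{6}$$

Up to shrinking $U$, there is a metric $h$ on $N$ which equals $g+3g(\Pi\cdot,\Pi\cdot)$ on $U$. There the volume is multiplied by $2^m$, and $|du_j|_h^2=(1-\frac34t_j)|du_j|^2$. The $h$-area of $M$ is $2^m\mathcal H^m(M)$. Since $\mu_j(N\setminus U)\to0$, Theorem 1 applied to $h$ gives
$$\mathcal H^m(M)\le\liminf_{j\to\infty}\Big[\mu_j(U)-\int_U\Big(1-\big(1-\tfrac34t_j\big)^{p/2}\Big)d\nu_j\Big].$$
The integrand is at least $\frac38t_j$, and $\mu_j(U)\to\mathcal H^m(M)$. This proves (6).

Now fix $w\in\mathbb B$. At points of $M$, the splitting $TM\oplus T^\perp M$ is orthogonal for $g_w$, and $g_w=g$ on $T^\perp M$. Hence on $U$ we have
$$|du_j|_{g_w}^p=\big(1+O(t_j+d_M)\big)|du_j|^p.$$
For the same reason, the density $\rho_w$ of $\mathrm{vol}_{g_w}$ with respect to $\mathrm{vol}_g$ restricts on $M$ to the Jacobian of $x\mapsto x_w$. From (6) and $\mu_j\rightharpoonup\mathcal H^m\llcorner M$ we get
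$$F_{\epsilon_j}(u_j,w)=\int_N\rho_w\,d\mu_j+o(1)\to\int_M\rho_w\,d\mathcal H^m=A(w).$$

By homogeneity, the $w$-derivatives of $|du|^p_{g_w}\rho_w$ up to order three are bounded by $C|du|^p$, uniformly for $1\le p\le k$. So the functions $F_{\epsilon_j}(u_j,\cdot)$ are bounded in $C^3(\mathbb B)$, and the Arzelà–Ascoli theorem upgrades the convergence to $C^2$. ∎

## 5. Proof of Proposition 8: existence of an optimal family

The construction is of the same kind as those in [ABO]. We orient the normal bundle so that $z/|z|$, written in a positive normal frame, has Jacobian $+[\![M]\!]$. Let $SM$ be the unit normal bundle. On a small tube $\bar B_\rho(M)$ we use the coordinates $\exp_x(r\vartheta)$, with $(x,\vartheta)\in SM$.

**Step 1 (outside the tube).** Let $Y:=N\setminus B_\rho(M)$, so that $\partial Y\cong SM$. In the exact sequence
$$H^{k-1}(Y)\to H^k(N,Y)\to H^k(N)$$
with integer coefficients, the Thom class is sent to the Poincaré dual of $[\![M]\!]$, which is zero. Hence there is a class $\gamma\in H^{k-1}(Y)$ taking the value $1$ on every normal sphere.

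Triangulate $Y$, with $\partial Y$ a subcomplex, and represent $\gamma$ by a simplicial cocycle. Let $v$ be a Lipschitz map from the $(k-1)$-skeleton to $S^{k-1}$ which is constant on the $(k-2)$-skeleton and has the degrees prescribed by the cocycle. By the cocycle condition and Hopf's theorem, $v$ has a Lipschitz extension to the $k$-skeleton. We extend it to the simplices of dimension $k+1,\dots,n$, one dimension at a time, homogeneously from the barycenters.

Homogeneous extension in dimension greater than $k$ preserves $W^{1,k}$. Thus $v\in W^{1,k}(Y)$, and its trace $\hat v_0$ belongs to $W^{1,k}(SM)$. The map $v$ is locally Lipschitz outside the dual skeleton $\Sigma$, of codimension $k+1$, and it represents $\gamma$ on $Y\setminus\Sigma$. The compact set $\Sigma':=\pi(\Sigma\cap\partial Y)$ has dimension at most $m-2$. For $x\in M\setminus\Sigma'$, the map $\hat v_0(x,\cdot)$ has degree one.

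**Step 2 (inside the tube).** Fix $\delta>0$. Choose finitely many disjoint closed discs $D_i\subset M\setminus\Sigma'$ such that the integral of $|d\hat v_0|^k$ over the fibers above $M\setminus\bigcup_iD_i$ is less than $\delta$.

A positive orthonormal frame identifies $SM|_{D_i}$ with $D_i\times S^{k-1}$. By Hopf's theorem there is a Lipschitz homotopy $H_i(x,\vartheta,t)$ from $\hat v_0$ to the map $(x,\vartheta)\mapsto\vartheta$. Take cut-off functions $\chi_i$, compactly supported in the interior of $D_i$, and set
$$\hat v_t(x,\vartheta):=H_i(x,\vartheta,t\chi_i(x))\ \text{ over }D_i,\qquad\hat v_t:=\hat v_0\ \text{ elsewhere}.$$
The derivative of $\hat v_1$ along the fibers, denoted $d_\vartheta\hat v_1$, is bounded over $D_i$ independently of $\chi_i$. If the sets $\{\chi_i\ne1\}\cap D_i$ have small enough measure, then
$$\int_{SM}|d_\vartheta\hat v_1|^k\le c_k\mathcal H^m(M)+2\delta.\tag{7}$$
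We extend $v$ to the tube by $v:=\hat v_{t(r)}$, with $t(r):=\min\{1,2-2r/\rho\}$.

**Step 3 (Jacobian and energy).** We have $v\in W^{1,k}_{loc}(N\setminus M)$ and $|v|=1$, so $j(v)$ is closed on $N\setminus M$. Integrating by parts outside $B_r(M)$ and letting $r\to0$, we obtain
$$\langle J(v),\beta\rangle=\int_M\deg\hat v_1(x,\cdot)\,\beta=\int_M\beta.$$
Thus $J(v)=[\![M]\!]$.

For $r<\rho/2$ we have $|dv|\le r^{-1}(|d_\vartheta\hat v_1|+Cr|d\hat v_1|)$, and the volume element is $(1+O(r))r^{k-1}\,dr\,d\mathrm{vol}_{SM}$.

For (1) we take $u_\epsilon:=v$. The measures $\epsilon r^{\epsilon-1}dr$ converge to the Dirac mass at $0$, so (7) gives
$$\limsup_{\epsilon\to0}E_\epsilon(u_\epsilon)\le\mathcal H^m(M)+2\delta/c_k.$$
For (2) we take $u_\epsilon:=\min\{1,d_M/\epsilon\}\,v$. The integral in (2) over $B_\epsilon(M)$ stays bounded, and the region $\epsilon<r<\rho/2$ gives the same estimate. Moreover $j(u_\epsilon)\to j(v)$ in $L^1$.

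We conclude by letting $\delta\to0$ slowly with $\epsilon$, since the matching lower bound is given by Theorem 1. ∎

## 6. Proof of Theorem 4: structure of the singular set

Write $\mu_p:=\mu(u_p)$. By the monotonicity formula for stationary maps, there are constants $C,r_*>0$, depending only on $N$, such that
$$\theta_p(x,r):=e^{Cr}\,\frac{\mu_p(B_r(x))}{\alpha_mr^{n-p}}$$
is nondecreasing in $r\in(0,r_*]$. The density $\Theta_p(x):=\lim_{r\to0}\theta_p(x,r)$ is upper semicontinuous. We denote by $u_p^{x,r}$ the rescaled map $y\mapsto u_p(\exp_x(ry))$ on $T_xN\cong\mathbb R^n$.

We quote two results.

**(A)** ([TW], [NVV].) Let $u$ be a stationary $p$-harmonic map into a sphere, with $p$ not an integer. At every point the rescalings subconverge strongly in $W^{1,p}_{loc}$ to tangent maps, which are $0$-homogeneous and weakly $p$-harmonic. At singular points the tangent maps are nonconstant. The points where no tangent map is invariant along an $m$-dimensional subspace form a set of Hausdorff dimension at most $m-1$.

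**(B)** (Reifenberg's theorem, in the form of [CC, Theorems A.1.2–A.1.3].) Call a compact metric space *$(\delta,r)$-flat* if each of its balls of radius $s\le r$ is within Gromov–Hausdorff distance $\delta s$ of a ball of radius $s$ in $\mathbb R^m$. There is $\delta(m)>0$ such that two $(\delta(m),r)$-flat spaces at Gromov–Hausdorff distance less than $\delta(m)r$ are homeomorphic.

**Step 1 (singular points of small density).** We claim that there is $c_1>0$, independent of $p\in[k-\frac12,k)$, such that
$$\dim_{\mathcal H}\big(\operatorname{Sing}(u_p)\cap\{\Theta_p<c_1\}\big)\le m-1.\tag{8}$$
By (A), it suffices to bound $\Theta_p(x)$ from below when $x$ has a tangent map of the form $\phi(z/|z|)$, with $z\in\mathbb R^k$ and $\phi:S^{k-1}\to S^{k-1}$ nonconstant and weakly $p$-harmonic.

Testing the equation for $\phi$ with a constant vector gives $\int|d\phi|^p\phi=0$. Hence the image of $\phi$ is not contained in an open hemisphere. Since $p\ge k-\frac12>k-1$, Morrey's inequality yields $\int|d\phi|^p\ge c(k)>0$. Integrating over $B^m_{1/2}\times B^k_{1/2}$, we get
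$$\Theta_p(x)\ge\frac{k-p}{c_k}\,2^{-m}\int_0^{1/2}r^{k-1-p}\,dr\int_{S^{k-1}}|d\phi|^p\ge\frac{c(k)}{2^{m+1}c_k}=:c_1.$$

**Step 2 (blow-ups carrying a cycle are planes).** Let $p_j\to k$, $r_j\to0$ and $x_j\in N$. For each fixed small $s$, optimality gives
$$\limsup_{j\to\infty}\sup_x\theta_{p_j}(x,s)\le e^{Cs}\sup_x\frac{\mathcal H^m(M\cap\bar B_s(x))}{\alpha_ms^m},$$
and the right-hand side tends to $1$ as $s\to0$. By monotonicity and Theorem 1, the Jacobians and energy densities of $u_{p_j}^{x_j,r_j}$ subconverge to a pair $(S,\mu)$ on $\mathbb R^n$. Here $|S|\le\mu$, and for every $y$
$$R\mapsto\frac{\mu(B_R(y))}{\alpha_mR^m}\quad\text{is nondecreasing and at most }1.\tag{9}$$

We claim that if $S\ne0$, then $S=[\![T]\!]$ and $\mu=\mathcal H^m\llcorner T$ for an oriented affine $m$-plane $T$. The proof uses second moments, as in the theory of uniform measures [Pr].

At $|S|$-a.e. point the density of $|S|$ is at least $1$, so the ratio in (9) is identically $1$ there. Consequently, the smooth function
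$$f(y):=\int e^{-\pi|z-y|^2}d\mu(z)$$
is at most $1$ everywhere and equals $1$ on $\operatorname{spt}S$. After a translation, we can assume that the ratio is identically $1$ at the origin and that $S$ has an approximate tangent plane $T$ there.

Every unit vector $e\in T$ is a limit of directions of points of $\operatorname{spt}S$ tending to $0$. Since $\nabla f=0$ on $\operatorname{spt}S$, we get $\nabla^2f(0)[e,e]=0$, that is,
$$\int\langle z,e\rangle^2e^{-\pi|z|^2}d\mu=\frac1{2\pi}.$$
On the other hand, $\mu(B_R)=\alpha_mR^m$ for all $R$, which gives $\int|z|^2e^{-\pi|z|^2}d\mu=\frac m{2\pi}$. Summing over an orthonormal basis of $T$ and subtracting, we find that $\mu$ is supported in $T$. By the constancy theorem, $S$ is a nonzero integer multiple of $[\![T]\!]$. The claim now follows from $|S|\le\mu$ and $\mu(B_R)=\alpha_mR^m$.

**Step 3 (good balls).** Fix a radial function $0\le\zeta\in C_c^\infty(B_1^n)$ with integral $1$ on the $m$-planes through the origin. Let
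$$a_p(x,r):=\max_\xi\,\langle J(u_p^{x,r}),\zeta\xi\rangle,$$
where $\xi$ ranges over the constant unit simple $m$-covectors. We say that $(x,r)$ is *good* if $a_p(x,r)\ge\frac12$. We also set
$$c_0:=(4\alpha_m\max\zeta)^{-1},\qquad\eta:=\min\{c_1,3^{-n}c_0\},\qquad Z'_p:=\{\Theta_p\ge\eta\}.$$
The set $Z_p'$ is compact, and we will see that it equals $Z_p$.

If the pairs $(x_j,r_j)$ in Step 2 are good, then $S\neq0$. The limit is thus a plane $T$, with $\int_T\zeta\ge\frac12$. It has two further properties.

First, if $y_j\to y\in T$ and $s_j\to s>0$, then
$$a_{p_j}\big(\exp_{x_j}(r_jy_j),s_jr_j\big)\to1,\tag{10}$$
because the changes of rescaled coordinates converge smoothly to similarities.

Second, if $\exp_{x_j}(r_jy_j)\in Z'_{p_j}$ and $y_j\to y$, then monotonicity gives $\mu(\bar B_R(y))\ge\eta\alpha_mR^m$ for all $R$. Hence
$$y\in T.\tag{11}$$

Arguing by contradiction, we deduce that there is $r_0\in(0,r_*/3)$ with the following property. For $p$ close to $k$ and every good pair $(x,r)$ with $r\le r_0$:

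- (a) $\theta_p(x,r)\ge c_0$;
- (b) $(x',r/2)$ is good for some $x'\in B_r(x)$;
- (c) if $x\in Z_p'$, then $(x,s)$ is good for all $s\in[r/2,r]$.

Indeed, (a) follows from $\int_T\zeta\ge\frac12$. Property (b) follows from (10) at a point of $T\cap B_1$. Property (c) follows from (11) and (10) with $y_j=0$.

Iterating (b), we get good pairs $(x^i,2^{-i}r)$ whose centers converge to a point $x^\infty$, with $\operatorname{dist}(x^i,x^\infty)\le2^{1-i}r$. By (a), $\theta_p(x^\infty,3\cdot2^{-i}r)\ge3^{-n}c_0$ for all $i$. Therefore
$$(x,r)\text{ good and }r\le r_0\quad\Longrightarrow\quad Z_p'\cap\bar B_{2r}(x)\ne\emptyset.\tag{12}$$

**Step 4 (convergence and flatness).** Define $a_M$ like $a_p$, with $[\![M]\!]$ in place of $J(u_p)$. Shrinking $r_0$, we can assume that $a_M(x,r)\ge\frac34$ for all $x\in M$ and $r\le r_0$. For each fixed $r$, we have $a_p(\cdot,r)\to a_M(\cdot,r)$ uniformly.

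By (12), every point of $M$ is then at distance $o(1)$ from $Z_p'$, uniformly. Conversely, monotonicity and $\mu_p\rightharpoonup\mathcal H^m\llcorner M$ force $Z_p'$ into any given neighborhood of $M$. Thus $Z'_p\to M$ in the Hausdorff distance.

In particular, for $p$ close to $k$ the pair $(x,r_0)$ is good for every $x\in Z'_p$. By (c),
$$(x,r)\text{ is good for all }x\in Z'_p\text{ and }0<r\le r_0.\tag{13}$$

Now take any $p_j\to k$, $r_j\to0$ and $x_j\in Z'_{p_j}$. By (13) and (11), a subsequence of the blow-ups converges to a plane $T$ through the origin. The rescaled sets $Z'_{p_j}$ converge to $T$ locally in the Hausdorff sense. One inclusion is (11). The other follows from (10) and (12), with $s$ arbitrarily small.

By contradiction again, there is $r_1>0$ such that $Z_p'$, with the distance of $N$, is $(\delta(m),r_1)$-flat for all $p$ close to $k$. Up to decreasing $r_1$, the same holds for $M$. By (B), $Z'_p$ is homeomorphic to $M$ for $p$ close to $k$.

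**Step 5 (identification with the support of the Jacobian).** By (13) we have $Z_p'\subseteq\operatorname{spt}J(u_p)$. Where $u_p$ is $C^1$ the form $j(u_p)$ is closed, so $\operatorname{spt}J(u_p)\subseteq\operatorname{Sing}(u_p)$.

By (8), the set $\operatorname{Sing}(u_p)\setminus Z_p'$ has dimension at most $m-1$. The current $J(u_p)$ is a flat $m$-chain, being the differential of an integrable form. A flat $m$-chain with $\mathcal H^m$-negligible support vanishes [Fe, 4.1.20]. Applying this to $\chi J(u_p)$, with $\chi\in C^\infty_c(N\setminus Z_p')$, we obtain $Z'_p=Z_p$.

Finally, let $k=2$. On a small ball disjoint from $Z_p$, the closed form $2\pi j(u_p)$ equals $d\phi$ for some $\phi\in W^{1,p}$. Up to adding a constant to $\phi$, we have $u_p=e^{i\phi}$. Then $\phi$ is a $p$-harmonic function, hence of class $C^{1,\alpha}$. This completes the proof of Theorem 4, and with it the proof of Theorem 2. ∎

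## 7. Proof of Theorem 1

It is enough to prove the following statement on a Euclidean ball $B$. If the energies $E_{\epsilon_j}(u_j;B)$ are bounded, then $J(u_j)$ subconverges in $B$ to an integer rectifiable current $S$, with no boundary in $B$, and
$$\mathbb M(S)\le\liminf_{j\to\infty}E_{\epsilon_j}(u_j;B).\tag{14}$$
Indeed, compactness then follows by covering with charts. Applying (14) on small balls, in almost isometric charts, we get $|S|\le\mu$ by differentiation of measures.

For (2), this statement is [ABO, Theorem 1.1(i)], after a change of parameter. We reduce (1) to it by Lipschitz truncation.

Let $u\in W^{1,p}(B,S^{k-1})$, with $p=k-\epsilon$ and $\Lambda:=\int_B|du|^p\le C/\epsilon$. Let $u^*$ be the maximal function of $|du|\mathbf 1_B$. Then $|du|\le u^*$ a.e. and $\int(u^*)^p\le C\Lambda$, with a constant independent of $p\in[\frac32,k]$.

For each $t>0$ there is a $Ct$-Lipschitz map $v_t$ with $|v_t|\le1$ which agrees with $u$ a.e. on $\{u^*\le t\}$. Hence
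$$\int_B\big(|dv_t|^k+t^kW(v_t)\big)\le I(t):=\int_{\{|du|\le t\}}|du|^k+Ct^k\,|\{u^*>t\}|.$$
Let $t_0:=\exp(\epsilon^{-1/2})$. By Fubini's theorem and a direct computation,
$$\int_0^\infty I(t)\,\frac{dt}{t^{1+\epsilon}}\le\Big(\frac1\epsilon+C\Big)\Lambda,\qquad\int_{t_0}^\infty\log t\,\frac{dt}{t^{1+\epsilon}}=\frac{1+o(1)}{\epsilon^2}.$$
So there is $t\ge t_0$ with $I(t)\le(1+o(1))\,\epsilon\Lambda\log t$. In other words, the energy (2) of $v_t$, with parameter $1/t$, is at most $(1+o(1))E_\epsilon(u;B)$. Moreover,
$$\|j(u)-j(v_t)\|_{L^1(B)}\le C\int_{\{u^*>t\}}(u^*)^{k-1}\le Ct^{k-1-p}\Lambda\le C\epsilon^{-1}t_0^{-1/2}\to0.$$
Thus $J(u)$ and $J(v_t)$ have the same limits, and (14) for (1) follows from (14) for (2). ∎
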